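\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Inverse problem for birefringent Maxwell media]{Recovery of independent anisotropic permittivity and permeability in Maxwell's equations from boundary Cauchy data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inverse boundary value problem for Maxwell's equations in a bounded domain of $\R^3$. The permittivity and permeability are smooth anisotropic tensors with no relation between them, so the speed of a wave depends on its polarization. The data are the Cauchy data on an interval of frequencies, or at a sequence of frequencies tending to zero. By the recent solution of the anisotropic Calder\'on problem, the static limit determines each tensor up to its own change of variables. The relative position of the two tensors first appears in a lower order term, which is a nonlocal linking number. Using Carleman estimates and layer stripping, we prove that this term forces the two changes of variables to coincide, under explicit geometric conditions. The conditions hold on an open and dense set of media, and nothing is assumed about the competing medium.
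\end{abstract}

\maketitle

\section{Introduction}

Many works recover the permittivity $\e$ and the permeability $\mu$ of a body from electromagnetic measurements on its surface (see \cite{OPS,KLS,KSU}). These interior uniqueness theorems assume that $\mu$ is a scalar multiple of $\e$, so that both polarizations travel at the same speed. This excludes birefringence, which is the usual behavior of an anisotropic material.

Without that assumption, $\e$ and $\mu$ define two unrelated Riemannian metrics. The characteristic variety is then a Fresnel quartic with conical points. There is no single travel time metric on which to build the boundary control method, and no common conformal class in which to construct complex geometrical optics solutions.

Our goal is to recover both tensors, up to the one change of variables that can never be detected. We work at low frequency. To leading order the system splits into an electrostatic and a magnetostatic problem. These determine the two metrics separately, but they do not see how one metric is placed relative to the other. This leaves a diffeomorphism $\psi$, that is, three unknown functions of three variables. We show that $\psi$ enters a lower order term through the linking number of an electric and a magnetic flux.

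Our strategy for this nonlocal term resembles that of Bhattacharyya, de Hoop and Katsnelson \cite{BHK}. In their acoustic-gravitational problem the density is invisible at leading order, and at the next order it is entangled with a gravitational potential. They treat the potential as a further unknown that solves a Poisson equation. It is then carried through a layer stripping argument by Carleman estimates for an elliptic system. We argue similarly with a potential for the linking number. The new difficulty is that our potential depends on two points. It solves one Poisson equation in each of them, and it must be continued up to a very thin neighborhood of the diagonal.

\subsection*{History of the problem}
Ola, P\"aiv\"arinta and Somersalo \cite{OPS} proved uniqueness for isotropic media at a fixed frequency. Kurylev, Lassas and Somersalo \cite{KLS} solved the time domain problem for smooth anisotropic media in which $\e$ and $\mu$ are proportional. Kenig, Salo and Uhlmann \cite{KSU} treated proportional tensors at a fixed frequency in certain conformal classes. For independent tensors, Krupchyk, Kurylev and Lassas \cite{KKL} recovered the Betti numbers of the underlying manifold, and Holman and Torega \cite{HT} studied recovery at the boundary. We know of no interior uniqueness theorem for general smooth media of this kind. The related problem of anisotropic elasticity is discussed in \cite{ISSW}, where generic boundary values are recovered.

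The passage from Maxwell's equations to Calder\'on's problem at low frequency was studied by Lassas \cite{Las}. The anisotropic Calder\'on problem was solved for real analytic metrics in \cite{LeU,LaU}, and for smooth metrics in the recent preprint \cite{OAI}.

Several of our tools are adapted from complex analysis. The continuation of separately harmonic functions is modeled on the cross theorems of Bernstein, Siciak and Zakharyuta (see \cite{JP}). We prove it in the manner of Ehrenpreis's proof of Hartogs' theorem \cite{Ehr}, using weights to control supports as in \cite{AV}. Our test functions are analogs of almost analytic extensions from a totally real submanifold \cite{HW}. In Calder\'on's problem, the continuation of Green's functions goes back to \cite{LaU}. From \cite{OAI} we use only the statement, and we claim no priority over its methods.

\subsection*{Notation and statement of the main theorem}
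Let $\Omega\subset\R^3$ be a bounded domain with smooth connected boundary. A \emph{medium} is a pair $(\e,\mu)$ of smooth, real, symmetric, positive definite matrix functions on $\overline\Omega$. Define the metrics
\[
g_\e=(\det\e)\,\e^{-1},\qquad g_\mu=(\det\mu)\,\mu^{-1}.
\]
The Hodge star $*_\e$ of $g_\e$ sends a one-form $E$ to the flux form of the vector field $\e E$, and likewise for $\mu$. In any oriented chart we write $\e$ for $\sqrt{\det g_\e}\,g_\e^{-1}$, and similarly for $\mu$. Maxwell's equations at frequency $k$ are
\begin{equation}\label{e:max}
dE=ik*_\mu H,\qquad dH=-ik*_\e E .
\end{equation}
The Cauchy data set $\cC_k$ consists of the pullbacks to $\p\Omega$ of all solutions $(E,H)$ that are smooth on $\overline\Omega$. It is unchanged when both metrics are pulled back by one diffeomorphism that fixes the boundary. Objects attached to a second medium carry a tilde.

The geometric condition in our theorem, \emph{admissibility}, is given in Definition \ref{d:adm}. It involves no convexity and no condition on rays.

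\begin{theorem}\label{t:main}
Let $(\e,\mu)$ be an admissible medium and let $(\tilde\e,\tilde\mu)$ be any medium. Suppose that $\cC_k=\tilde\cC_k$ for a sequence of nonzero frequencies $k\to0$. Then there is a diffeomorphism $\Phi$ of $\overline\Omega$, equal to the identity on $\p\Omega$, such that
\[
g_{\tilde\e}=\Phi^*g_\e,\qquad g_{\tilde\mu}=\Phi^*g_\mu .
\]
The admissible media contain an open and dense subset of all media in the $C^\infty(\overline\Omega)$ topology.
\end{theorem}

\begin{remark}
Outside a discrete set of real frequencies, $\cC_k$ is the graph of the admittance map, which is holomorphic in $k$. The hypothesis therefore holds if the Cauchy data agree on any interval of frequencies. By the Laplace transform, it also holds if the time domain admittance maps agree for all positive times.
\end{remark}

We use the main theorem of the preprint \cite{OAI} in the following special case.

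\begin{theorem}[\cite{OAI}]\label{t:cal}
Let $g,\tilde g$ be smooth metrics on $\overline\Omega$. Suppose that the harmonic extensions of every $f\in C^\infty(\p\Omega)$ have the same Dirichlet energy for $g$ and for $\tilde g$. Then $\tilde g=\Phi^*g$ for a diffeomorphism $\Phi$ of $\overline\Omega$ equal to the identity on $\p\Omega$.
\end{theorem}

This result serves only to produce one diffeomorphism for $\e$ and another for $\mu$. Our contribution is the proof that any two such diffeomorphisms coincide, and that proof does not depend on \cite{OAI}.

The paper is organized as follows. Section \ref{s:pre} states the geometric assumptions and derives the linking identity. Section \ref{s:bd} recovers the differential of $\psi$ at the boundary, which starts the layer stripping. Section \ref{s:int} contains the interior argument and the proof of Theorem \ref{t:main}. Section \ref{s:disc} describes what remains open. Three computations are left to the appendices.

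\section{Preliminaries and notation}\label{s:pre}

\subsection*{Geometric assumptions}
A plane in $T_x\R^3$ is \emph{optic} if the restrictions of $g_\e$ and $g_\mu$ to it are proportional. The conormals of such planes are the optic axes of crystal optics. The medium is \emph{biaxial} at $x$ if $\e^{-1}\mu$ has three distinct eigenvalues there. In that case there are exactly two optic planes. Their union is the zero set of $g_\mu-\lambda g_\e$, where $\lambda$ is the middle eigenvalue of $g_\mu$ relative to $g_\e$. Locally they form two smooth plane fields.

For the plane $\{x_3=0\}$ we use the following test. For $\theta'\in\R^2$ let
\begin{equation}\label{e:schur}
q_\e\theta'\cdot\theta'=\min_{s\in\R}\ \e(\theta',s)\cdot(\theta',s).
\end{equation}
The symmetric matrix $q_\e$ is the inverse of the restriction of $\e^{-1}$ to the plane. Hence the plane is optic exactly when $q_\e$ and $q_\mu$ are proportional.

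A plane field is \emph{bracket generating} if its local sections and their iterated Lie brackets span every tangent space.

\begin{definition}\label{d:adm}
A medium is \emph{admissible} if it satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] There is a connected, dense, open set $G\subset\Omega$ on which the medium is biaxial and both optic plane fields are bracket generating. In addition, at some point of $\p\Omega$ the medium is biaxial and the tangent plane is not optic.
\item[(b)] The medium is biaxial on $\overline\Omega$, and the tangent plane of $\p\Omega$ is not optic at a dense set of boundary points. In addition, there is a function $\varkappa\in C^\infty(\overline\Omega)$ without critical points such that $\ker d\varkappa$ is nowhere optic.
\end{enumerate}
\end{definition}

Condition (b) is a foliation condition. It holds, with a linear $\varkappa$, for every homogeneous biaxial medium when $\p\Omega$ has no planar piece. Condition (a) is the generic one.

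\begin{lemma}\label{l:gen}
Condition \textup{(a)} holds on an open and dense set of media.
\end{lemma}

The proof is in Appendix \ref{a:gen}.

\subsection{Low frequency expansion}
Call $u$ \emph{$\e$-harmonic} if $d*_\e du=0$, and similarly for $\mu$. Since $\p\Omega$ is connected, closed two-forms on $\overline\Omega$ are exact. Hodge theory \cite{Sch} gives a linear operator $R_\mu$ from closed two-forms to one-forms with
\[
dR_\mu J=J,\qquad d*_\mu R_\mu J=0,
\]
which is bounded from $H^s$ to $H^{s+1}$ for every integer $s\ge0$. Define $R_\e$ in the same way.

Let $u\in C^\infty(\overline\Omega)$ be $\e$-harmonic. For small $k$, solve
\[
E=du+k^2R_\e*_\mu R_\mu*_\e E
\]
by a Neumann series in the space $\{E\in L^2:d*_\e E=0\}$, and put $H=-ikR_\mu*_\e E$. This is a smooth solution of \eqref{e:max}, and in every Sobolev norm
\begin{equation}\label{e:I}
E=du+k^2E_2+O(k^4),\qquad H=-ikH_1+O(k^3),\qquad dH_1=*_\e du .
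\end{equation}
In the same way, a $\mu$-harmonic function $v$ gives a solution
\begin{equation}\label{e:II}
\begin{gathered}
H'=dv+k^2H_2'+O(k^4),\qquad E'=ikE_1'+O(k^3),\\
dE_1'=*_\mu dv,\qquad dH_2'=*_\e E_1' .
\end{gathered}
\end{equation}

For two solutions in one medium, $d(E\wedge H')=ik(\mu H\cdot H'+\e E\cdot E')\,dx$ is symmetric in the two solutions. Therefore
\begin{equation}\label{e:rec}
\int_{\p\Omega}\big(E\wedge H'-E'\wedge H\big)=0 .
\end{equation}
If $\cC_k=\tilde\cC_k$, this also holds for a pair consisting of one solution in each medium.

From now on assume the hypotheses of Theorem \ref{t:main}. Use \eqref{e:rec} with a solution of type \eqref{e:I} in each medium. The coefficient of $k$ and Stokes' theorem give
\[
\int_{\p\Omega}u*_{\tilde\e}d\tilde u=\int_{\p\Omega}\tilde u*_\e du .
\]
Taking $u=\tilde u$ on the boundary shows that the Dirichlet energies of $g_\e$ and $g_{\tilde\e}$ agree. Solutions of type \eqref{e:II} give the same conclusion for $g_\mu$ and $g_{\tilde\mu}$. Apply Theorem \ref{t:cal} twice, and pull the second medium back by the inverse of the first diffeomorphism. We may then assume that
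\begin{equation}\label{e:psi}
g_{\tilde\e}=g_\e,\qquad g_{\tilde\mu}=\psi^*g_\mu,
\end{equation}
where $\psi$ is a diffeomorphism of $\overline\Omega$ equal to the identity on $\p\Omega$. We must show that $\psi$ is the identity.

\subsection{The linking identity}

\begin{lemma}\label{l:link}
Let $u$ be $\e$-harmonic and $v$ be $\mu$-harmonic, both smooth on $\overline\Omega$. With $H_1$ as in \eqref{e:I},
\begin{equation}\label{e:link}
\int_\Omega H_1\wedge\big(\psi^*(*_\mu dv)-*_\mu dv\big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
For the solutions \eqref{e:I} and \eqref{e:II}, the coefficient of $k^2$ in \eqref{e:rec} is
\[
\int_{\p\Omega}\big(du\wedge H_2'+E_2\wedge dv-E_1'\wedge H_1\big)=0 .
\]
The same identity holds when \eqref{e:II} is constructed in the second medium from $\tilde v=\psi^*v$. Subtract the two identities and put $Y=\tilde E_1'-E_1'$. Since $\tilde v=v$ on the boundary and $d(\tilde H_2'-H_2')=*_\e Y$, we obtain
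\[
\int_{\p\Omega}\big(u*_\e Y+Y\wedge H_1\big)=0 .
\]
Now $d(u*_\e Y)=Y\wedge*_\e du=Y\wedge dH_1$. So Stokes' theorem gives $\int_\Omega dY\wedge H_1=0$, which is \eqref{e:link}.
\end{proof}

The integral of $H_1\wedge*_\mu dv$ is the cross helicity, or average linking number, of the fluxes $\e\nabla u$ and $\mu\nabla v$ (see \cite{AK}). The lemma says that it does not change when the second flux is moved by $\psi$.

For layer stripping we need this identity relative to any region already recovered. Extend $g_\e$ and $g_\mu$ smoothly to $S^3=\R^3\cup\{\infty\}$. Extend $\psi$ by the identity, which gives a bi-Lipschitz homeomorphism. Let $\omega_0=S^3\setminus\overline\Omega$. Let $\omega$ be the component of the interior of $\{x:\psi(x)=x\}$ that contains $\omega_0$, and put $F=S^3\setminus\omega$. Then $\psi(F)=F$.

Let $\cH_\e(\omega)$ be the space of $u\in C^\infty(S^3)$ such that $d*_\e du$ is compactly supported in $\omega$. This three-form has integral zero and $\omega$ is connected, so it is the differential of a two-form compactly supported in $\omega$. Hence there is a one-form $a$ on $S^3$ with $da=*_\e du$ near $F$. For $v\in\cH_\mu(\omega)$ choose $b$ with $db=*_\mu dv$ near $F$, and set
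\begin{equation}\label{e:L}
\cL(u,v)=\int_{S^3}da\wedge(\psi^*b-b)=\int_{S^3}a\wedge(\psi^*db-db).
\end{equation}
Both integrands vanish off $F$. Thus the first expression does not depend on the choice of $a$, and the second does not depend on the choice of $b$.

\begin{lemma}\label{l:runge}
$\cL=0$ on $\cH_\e(\omega)\times\cH_\mu(\omega)$.
\end{lemma}

\begin{proof}
The form $\psi^*b-b$ has zero pullback to $\p\Omega$. So Lemma \ref{l:link} and Stokes' theorem give $\cL=0$ on $\cH_\e(\omega_0)\times\cH_\mu(\omega_0)$.

Fix $v\in\cH_\mu(\omega_0)$. The distribution $u\mapsto\int*_\e du\wedge(\psi^*b-b)$ is supported in $F$ and annihilates constants. It therefore has the form $u\mapsto\langle U,d*_\e du\rangle$, where $U$ is $\e$-harmonic in $\omega$. Since it vanishes on $\cH_\e(\omega_0)$, the function $U$ is constant on $\omega_0$. By unique continuation $U$ is constant on $\omega$, so $\cL(u,v)=0$ for all $u\in\cH_\e(\omega)$. Now fix such a $u$ and repeat the argument in $v$, using the second expression in \eqref{e:L}.
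\end{proof}

\section{Boundary determination}\label{s:bd}

To start the layer stripping we need the extension of $\psi$ to be differentiable across part of the boundary.

\begin{proposition}\label{p:bd}
If $x_0\in\p\Omega$ and $T_{x_0}\p\Omega$ is not optic, then $d\psi(x_0)=I$.
\end{proposition}

\begin{proof}
Choose coordinates in which $\Omega$ is $\{x_3>0\}$. Then
\[
\psi(x)=x+x_3z(x')+O(x_3^2),\qquad 1+z_3>0 .
\]
For $\xi'\in\R^2\setminus0$ let $\xi=(\xi',s_1)$ and $\eta=(-\xi',s_2)$ solve $\e\xi\cdot\xi=0$ and $\mu\eta\cdot\eta=0$, with $\operatorname{Im}s_1,\operatorname{Im}s_2>0$. In Appendix \ref{a:bd} we compute the principal symbol of \eqref{e:link} and find that
\begin{equation}\label{e:sym}
\det(z,\e\xi,\mu\eta)=0 .
\end{equation}

Put $b_1=\e e_3/\e_{33}$ and $b_2=\mu e_3/\mu_{33}$, so that both have third component $1$. Up to positive factors, $\e\xi=a_1+ib_1$ and $\mu\eta=-a_2+ib_2$. Here $a_1$ and $a_2$ are tangential, and they are positive multiples of $q_\e\xi'$ and $q_\mu\xi'$. The real part of \eqref{e:sym} reads
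\[
z_3\,(a_1\wedge a_2)=-\det(z,b_1,b_2).
\]
The right side does not depend on $\xi'$. The number $a_1\wedge a_2$ vanishes when $\xi'$ is an eigenvector of $q_\e^{-1}q_\mu$. It does not vanish identically, because the plane is not optic. Hence $z_3=0$.

The imaginary part of \eqref{e:sym} now says that $z\wedge(a_1+a_2)=0$. Choose $\xi'$ with $\xi'\cdot z=0$. Since $\xi'\cdot(a_1+a_2)>0$, we conclude that $z=0$.
\end{proof}

\section{Interior determination and proof of the main theorem}\label{s:int}

The following proposition is the step that removes one layer.

\begin{proposition}\label{p:loc}
Let $B'\subset\omega$ be an open round ball and let $x_0\in\p B'$. Suppose that the medium is biaxial at $x_0$, that $T_{x_0}\p B'$ is not optic, and that $\psi$ is $C^{1,1}$ near $x_0$. Then $x_0\in\omega$.
\end{proposition}

\subsection{Proof of Theorem \ref{t:main}}
By \eqref{e:psi} and Lemma \ref{l:gen}, it remains to prove that $\psi$ is the identity.

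Suppose first that (b) holds. By Proposition \ref{p:bd} and continuity, $d\psi=I$ on $\p\Omega$, so $\psi$ is $C^{1,1}$ on $S^3$. If $F$ is not empty, let $x_0$ minimize $\varkappa$ on $F$. A small ball in $\omega$ is tangent to the level set of $\varkappa$ at $x_0$. Proposition \ref{p:loc} gives $x_0\in\omega$, a contradiction.

Suppose next that (a) holds. Near the boundary point named there, Proposition \ref{p:bd} shows that $\psi$ is $C^{1,1}$. By Proposition \ref{p:loc} this point lies in $\omega$, so $\omega$ meets $G$.

Assume that $F$ also meets $G$. An exterior normal of $F$ is a nonzero covector $(x,df(x))$, where $x\in F$ and the $C^2$ function $f$ has a local maximum on $F$ at $x$. Since $G$ is connected, there is an exterior normal $(x_0,\nu)$ with $x_0\in G$. By Proposition \ref{p:loc}, every exterior normal over $G$ annihilates an optic plane.

Let $V_1,V_2$ span, near $x_0$, the optic plane field that $\nu$ annihilates. The other optic plane is different. So the functions $V_j(x)\cdot\xi$, cut off to a small neighborhood of $(x_0,\nu)$, vanish on all exterior normals and their negatives. By Bony's theorem \cite[Corollary 8.5.10]{H1}, the smooth functions with this property are closed under Poisson brackets. Hence $\nu$ annihilates all iterated Lie brackets of $V_1$ and $V_2$ at $x_0$, which contradicts (a).

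Thus $G\subset\omega$. Since $G$ is dense, $\psi$ is the identity. \qed

\medskip
The rest of this section proves Proposition \ref{p:loc}.

\subsection{The linking potential}
Apply an orientation preserving M\"obius transformation so that $x_0=0$ and $S^3\setminus B'=\overline B$, where $B=\{|x-e_3|<1\}$. Then $|x|^2\le2x_3$ on $\overline B$, and the plane $\{x_3=0\}$ is not optic at $0$. Put
\[
X(x)=\psi(x)-x,\qquad x^s=x+sX(x),\qquad \cS=\{(x,x^s):x\in\overline B,\ 0\le s\le1\}.
\]
The displacement $X$ is Lipschitz and supported in $\overline B$, and $\cS\subset\overline B\times\overline B$. Near $0$ it is $C^{1,1}$, with $dX(0)=0$. On $\overline B$ we therefore have
\begin{equation}\label{e:X}
|X(x)|\le Cx_3,\qquad X(x)=o(x_3)\ \text{ as }x\to0 .
\end{equation}

Define a distribution supported in $\cS$ by
\begin{equation}\label{e:T}
\cT(w)=\sum_{i,j}\int_0^1\!\!\int_B\det\big(\mu(x^s)e_j,\,X,\,(I+s\,dX)\e(x)e_i\big)\,(\p_{x_i}\p_{y_j}w)(x,x^s)\,dx\,ds .
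\end{equation}
Let $u$ be $\e$-harmonic and $v$ be $\mu$-harmonic near $\overline B$. After a cutoff in $B'$ they belong to $\cH_\e(\omega)$ and $\cH_\mu(\omega)$. The homotopy formula gives $\psi^*(*_\mu dv)-*_\mu dv=d\gamma$, where
\[
\gamma(V)=\int_0^1\det\big((\mu\nabla v)(x^s),X,(I+s\,dX)V\big)\,ds .
\]
The form $\gamma$ vanishes off $F$. By \eqref{e:L} and Lemma \ref{l:runge},
\begin{equation}\label{e:ann}
\cT(u\otimes v)=\int*_\e du\wedge\gamma=\cL(u,v)=0 .
\end{equation}

Write $P_1=\nabla_x\cdot\e(x)\nabla_x$ and $P_2=\nabla_y\cdot\mu(y)\nabla_y$. A function annihilated by both is \emph{separately harmonic}. Such a function is smooth, because $P_1+P_2$ is elliptic.

Let $G_1,G_2$ be the Dirichlet Green's functions of $P_1,P_2$ in a ball $\hat B\supset\overline B$. Define
\[
W(x,y)=\cT\big(G_1(x,\cdot)\otimes G_2(y,\cdot)\big).
\]
The bound $|\nabla G_j|\le C|x-x'|^{-2}$ and Fubini's theorem show that $W\in L^1(\hat B^2)$, and $P_1P_2W=\cT$. By \eqref{e:ann}, $W=0$ when both points lie outside $\overline B$. So we can define the \emph{linking potential} on $\hat B^2\setminus\overline B{}^2$ by
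\[
K=W\ \text{ if }x\notin\overline B,\qquad K=0\ \text{ if }y\notin\overline B .
\]
It solves the system
\begin{equation}\label{e:K}
P_1K=0,\qquad P_2K=P_2W .
\end{equation}

Away from $\cS$ this system has local solutions of controlled size. Let $O\times O'$ be an open product disjoint from $\cS$. Define $W^O$ like $W$, but integrate in \eqref{e:T} only over $B\setminus O$. Then $P_1W^O=0$ for $x\in O$, and $P_2(W-W^O)=0$ for $y\in O'$. Hence
\begin{equation}\label{e:part}
W^O\text{ solves \eqref{e:K} in }O\times O',\qquad\|W^O\|_{L^1(\hat B^2)}\le C,
\end{equation}
with $C$ independent of $O$.

Consider the closed sets $Z$ with $\cS\subset Z\subset\overline B{}^2$ that have two properties: every fiber $Z_x=\{y:(x,y)\in Z\}$ is convex, and $K$ extends to a locally integrable solution of \eqref{e:K} in $\hat B^2\setminus Z$. The set $\overline B{}^2$ is one of them.

Any two such extensions agree where both are defined. Indeed, their difference is harmonic in $y$ and vanishes for $y\notin\overline B$, and the union of two compact convex sets does not disconnect $\hat B$. So the intersection of all these sets is again one of them. \emph{From now on $Z$ denotes this smallest set, and $K$ its extension.} We will show that near the origin $Z$ is essentially as thin as $\cS$.

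\subsection{Elliptic continuation in two variables}
Let $P=\nabla\cdot\sigma\nabla$, with $\sigma$ smooth and positive definite. For a covector $\xi\ne0$ put $n=\sigma\xi/(\sigma\xi\cdot\xi)$. Let $m$ denote any vector with $\xi\cdot m=0$ that has the same $g_\sigma$-length as $n$. Thus $\xi\cdot n=1$, and both vectors have length comparable to $|\xi|^{-1}$.

A function $\alpha$ is a \emph{Carleman weight} at a point if $\xi=d\alpha\neq0$ there and its covariant Hessian satisfies
\[
\nabla^2\alpha(n,n)+\nabla^2\alpha(m,m)>0\quad\text{for all such }m.
\]
On a small ball $O$ we then have H\"ormander's estimate \cite[Section 8.3]{H63}:
\begin{equation}\label{e:carl}
\|e^{\tau\alpha}u\|_{L^2}\le C\|e^{\tau\alpha}Pu\|_{L^2},\qquad u\in H_0^2(O),\quad\tau\ge\tau_0 .
\end{equation}
The constants are stable under small perturbations of $\sigma$.

Let $\Psi(x,y)$ be smooth near $p=(x_1,y_1)$, with $\Psi(p)=0$ and $d\Psi(p)=(\xi,\eta)$, where $\xi,\eta\ne0$. We call $\Psi$ \emph{pseudoconvex} at $p$ if there are Carleman weights $\alpha$ for $P_1$ at $x_1$ and $\beta$ for $P_2$ at $y_1$ such that $\varphi=\alpha(x)+\beta(y)$ vanishes at $p$ and, for some $c>0$,
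\begin{equation}\label{e:pc}
\varphi\le-c\,|(x,y)-p|^2\quad\text{on }\{\Psi\le0\}\text{ near }p .
\end{equation}
We write $n_1,m_1$ for the vectors attached to $(\e,\xi)$, and $n_2,m_2$ for those attached to $(\mu,\eta)$.

\begin{lemma}\label{l:crit}
The function $\Psi$ is pseudoconvex at $p$ in each of the following cases.
\begin{enumerate}
\item[(i)] There are quadratic forms $Q_1,Q_2$ such that $\Psi''(V,V)\ge Q_1(V_1)+Q_2(V_2)$ for $V=(V_1,V_2)\in\ker d\Psi(p)$, and such that for all $m_1,m_2$,
\[
Q_1(n_1)+Q_1(m_1)+Q_2(n_2)+Q_2(m_2)>C_0\big(|\xi|^{-1}+|\eta|^{-1}\big).
\]
Here $C_0$ depends only on the coefficients, and $C_0=0$ if they are constant.
\item[(ii)] The coefficients are constant, $\Psi''(p)\ge0$, and $\Psi''(V^0,V^0)>0$ for $V^0=(n_1,-n_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $C_0$ so that $C_0|\xi|^{-1}$ and $C_0|\eta|^{-1}$ bound the Christoffel terms in the two Carleman conditions. Add $t(\xi\cdot V_1)^2$ to $Q_1$ and subtract $t(\eta\cdot V_2)^2$ from $Q_2$. This changes nothing on $\ker d\Psi(p)$. For a suitable $t$ we get
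\[
Q_1(n_1)+Q_1(m_1)>C_0|\xi|^{-1},\qquad Q_2(n_2)+Q_2(m_2)>C_0|\eta|^{-1}.
\]
These inequalities survive the subtraction of a small multiple of $|V_j|^2$ from $Q_j$. Let $\alpha,\beta$ be the quadratic polynomials that vanish at $x_1,y_1$ and have gradients $\xi,\eta$ and the resulting Hessians. They are Carleman weights. Since $\varphi''<\Psi''$ on $\ker d\Psi(p)$, we have $\varphi\le\Psi+C\Psi^2-c|(x,y)-p|^2$ near $p$. This gives \eqref{e:pc}.

(ii) Write $\Psi''(V,V^0)=l_1(V_1)+l_2(V_2)$ and $\lambda=\Psi''(V^0,V^0)$. On $\ker d\Psi(p)$ put $t=\xi\cdot V_1=-\eta\cdot V_2$. The inequality $\Psi''(V-tV^0,V-tV^0)\ge0$ gives the lower bound in (i) with
\[
Q_1=2(\xi\cdot V_1)l_1(V_1)-\lambda(\xi\cdot V_1)^2,\qquad Q_2=-2(\eta\cdot V_2)l_2(V_2).
\]
The sum in (i) then equals $\lambda>0$.
\end{proof}

The next lemma says that a pseudoconvex surface cannot touch $Z$ away from $\cS$. We need it at all scales. By \emph{rescaled coordinates} we mean coordinates obtained by applying one translation and dilation to both $x$ and $y$.

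\begin{lemma}\label{l:cut}
Let $\Psi$ be pseudoconvex at $p$ for a pair of coefficient matrices $\sigma_1,\sigma_2$, and suppose that $\Psi''_{yy}(p)$ is positive definite on $\ker\eta$. For every small neighborhood $\mathcal V$ of $p$ there are a neighborhood $\mathcal V'$ of $p$ and constants $\kappa,C>0$ with the following property.

Suppose that in some rescaled coordinates $\mathcal V\subset\hat B^2\setminus\cS$, that $\Psi\le\kappa$ on $Z\cap\mathcal V$, and that, up to a constant factor, $\e,\mu$ are within $\kappa$ of $\sigma_1,\sigma_2$ in $C^4(\mathcal V)$. Then $Z\cap\mathcal V'=\emptyset$, and
\begin{equation}\label{e:cut}
\|K\|_{L^1(\mathcal V')}\le C\big(1+\|K\|_{L^1(\mathcal V\cap\{\Psi>\kappa\})}\big),
\end{equation}
where the norms refer to the original Lebesgue measure.
\end{lemma}

\begin{proof}
\emph{Choice of sets.} Choose balls $O\ni x_1$ and $O'\ni y_1$ with $O\times O'\Subset\mathcal V$, on which \eqref{e:pc} and the estimates \eqref{e:carl} hold. We work inside $O\times O'$. Choose $\delta>0$ so that
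\[
S=\{\Psi\le0,\ \varphi\ge-2\delta\}
\]
is compact. Let
\[
R=\{y:|y-y_1|<r,\ \eta\cdot(y-y_1)>-a\},
\]
and let $\Gamma$ be the closed spherical part of $\p R$. By the assumption on $\Psi''_{yy}$, we have $\Psi(x_1,\cdot)>0$ on $\Gamma$ if first $r$ and then $a$ are small.

With $r$ small we can then choose a ball $O_1\ni x_1$ and $\delta'>0$ such that:
\begin{itemize}
\item $\mathcal V'=O_1\times R$ lies in $\{\varphi>-\delta/2\}$;
\item $\Psi>\delta'$ on $O_1\times\Gamma$;
\item $\{x\}\times R$ meets $\{\varphi>\delta'\}$ for every $x\in O_1$.
\end{itemize}
Let $\chi\in C_c^\infty(\{\varphi<\delta'\})$ equal $1$ near $S$. Choose $\kappa<\delta'$ so small that $\chi=1$ near $\{\Psi\le\kappa,\ \varphi\ge-2\delta\}$ and the Carleman estimates are uniform.

\emph{Construction of an extension.} By \eqref{e:part}, the function $U=K-W^O$ is separately harmonic off $Z$. Let $\vartheta\in C^\infty(\R)$ equal $1$ on $[-\delta,\infty)$ and be supported in $(-2\delta,\infty)$. Put
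\[
f_j=\vartheta(\varphi)P_j\big((1-\chi)U\big),\qquad g=P_1f_2-P_2f_1 .
\]
The $f_j$ are smooth and compactly supported in $\{\varphi<\delta'\}$. Since $P_1$ and $P_2$ commute, $g$ is supported in $\{\varphi\le-\delta\}$. Interior elliptic estimates bound $f_j$ and $g$ in $L^2$ by $CM$, where $M=\|U\|_{L^1(\{\Psi>\kappa\})}$. (If $M=\infty$, use a compact subset of $\{\Psi>\kappa\}$ instead; \eqref{e:cut} is then trivial.)

Write $\|f\|_\tau=\|e^{\tau\varphi}f\|_{L^2}$. In $L^2(O,e^{2\tau\alpha}dx)$ let $\Pi_\tau$ be the orthogonal projection onto the orthogonal complement of the closed subspace $P_1H_0^2(O)$. Let $T_\tau=P_1^{-1}(I-\Pi_\tau)$, with values in $H_0^2(O)$. By \eqref{e:carl} both operators are bounded uniformly in $\tau$. They act only in $x$, so they commute with $P_2$. For $w_\tau=T_\tau f_1$ we get
\[
P_2w_\tau=f_2-T_\tau g,\qquad P_1w_\tau=f_1-\Pi_\tau f_1,\qquad P_2\Pi_\tau f_1=-\Pi_\tau g .
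\]
The function $\Pi_\tau f_1$ has compact support in $y$, so the Carleman estimate in $y$ applies to it. Hence
\[
\|P_jw_\tau-f_j\|_\tau\le C\|g\|_\tau\le CMe^{-\delta\tau},\qquad j=1,2 .
\]
The norms $\|\cdot\|_\tau$ and $\|\cdot\|_{\tau+1}$ are uniformly equivalent. So the Carleman estimate in $x$ gives
\[
\|w_{\tau+1}-w_\tau\|_\tau\le CMe^{-\delta\tau}.
\]

As $\tau\to\infty$ through the integers, $w_\tau$ therefore converges in $L^2(\{\varphi>-\delta/2\})$. The limit $w$ has norm at most $CM$ and solves $P_jw=f_j$ there. Also
\[
\|w_\tau\|_\tau\le C\|f_1\|_\tau\le CMe^{\delta'\tau},
\]
so $w=0$ on $\{\varphi>\delta'\}$. Thus $U'=(1-\chi)U-w$ is separately harmonic in $\mathcal V'$. It equals $U$ where $\varphi>\delta'$, and its $L^1$ norm is at most $CM$.

\emph{Removal of a cap.} Let $x\in O_1$. The convex set $Z_x$ misses $\Gamma$. From any point of $R\setminus Z_x$, some ray parallel to $\ker\eta$ avoids $Z_x$ and reaches $\Gamma$. So $R\setminus Z_x$ is connected, and unique continuation in $y$ gives $U'=U$ there. Hence $U'+W^O$ extends $K$ to $\mathcal V'$.

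If $Z_x$ meets $R$, then the convex set $Z_x\cap\{\eta\cdot(y-y_1)>-a\}$ lies in $R$, because it misses $\Gamma$. In that case $Z_x\setminus R$ is the intersection of $Z_x$ with a closed half-space. So $Z\setminus\mathcal V'$ has convex fibers and contains $\cS$. By minimality, $Z\cap\mathcal V'=\emptyset$.

The $L^1$ bound for $U'$ in terms of $U$ is invariant under rescaling. Together with \eqref{e:part} it gives \eqref{e:cut}.
\end{proof}

\subsection{Localization of the potential}
We first use the assumption that the tangent plane is not optic.

\begin{lemma}\label{l:cone}
For $(x,y)\in Z$ we have $|y-x|=o(x_3)$ as $x\to0$.
\end{lemma}

\begin{proof}
\emph{Step 1: $|y|^2\le Cx_3$ on $Z$.} For large $\lambda$, the functions $e^{-\lambda x_3}$ and $e^{\lambda|y+e_3|^2}$ are Carleman weights throughout $\overline B$, and the second is strictly convex. For $M>0$ let
\[
f=Me^{-\lambda x_3}+e^{\lambda|y+e_3|^2}.
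\]
Then $f-f(p)$ is pseudoconvex at every $p\in\overline B{}^2$, as one sees by subtracting a small multiple of $|(x,y)-p|^2$. By Lemma \ref{l:cut}, the maximum of $f$ over $Z$ is attained on $\cS$.

On $\cS$ we have $|y+e_3|^2-1\le4y_3\le Cx_3$ by \eqref{e:X}. So for large $M$ the maximum is $f(0,0)$. The inequality $f\le f(0,0)$ on $Z$ gives the claim.

\emph{Step 2: $|y-x|\le Mx_3$ on $Z$ for large $M$.} Otherwise $|y-x|-Mx_3$ has a positive maximum over $Z$ at some point $p$. By \eqref{e:X}, $p\notin\cS$. Put $z=y-x$ at $p$. Step 1 gives $Mx_3<|z|\le C\sqrt{x_3}$, so $|z|\le C^2/M$.

At $p$ we have $\eta=z/|z|$ and $|\xi|\ge M-1$. Let $\perp$ denote projection onto $z^\perp$. The Hessian is
\[
\frac{|V_2^\perp-V_1^\perp|^2}{|z|}\ge\frac{|V_2^\perp|^2}{2|z|}-\frac{|V_1|^2}{|z|}.
\]
Since $m_2^\perp=m_2$, the sum in Lemma \ref{l:crit}(i) is at least $(c-CM^{-2})/|z|$. This tends to infinity with $M$, which contradicts Lemma \ref{l:cut}.

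\emph{Step 3: the tangent cone.} Let $Q$ be the set of limit points of $(y-x)/x_3$ as $x\to0$, where $(x,y)\in Z$ and $x\neq0$. It is compact and contains $0$. It lies in $\{z_3\ge-1\}$, because $y_3\ge0$ on $Z$. We must show that $Q=\{0\}$. Let
\[
h(\theta)=\max_{z\in Q}\theta\cdot z,\qquad\zeta(\theta)=\theta+h(\theta)e_3 .
\]
In the rest of the proof $\e$ and $\mu$ denote their values at $0$.

Let $\theta$ be a unit vector, not parallel to $e_3$, at which $h>0$ and $h$ is twice differentiable in the sense of Alexandrov. Then $z_0=\nabla h(\theta)$ is a nonzero point of $Q$. For large $r$ and all unit $\theta^*$ we have
\[
h(\theta^*)\le\theta^*\cdot z_0+r(1-\theta\cdot\theta^*).
\]
So $Q$ lies in the ball of radius $r$ about $z_*=z_0-r\theta$.

Choose $(x^{(j)},y^{(j)})\in Z$ realizing $z_0$ as a limit. Rescale about $x^{(j)}$, with unit length $x^{(j)}_3$. In these coordinates the coefficients converge to constants and the chosen points converge to $p=(0,z_0)$. By \eqref{e:X}, $\cS$ eventually misses a fixed neighborhood of $p$. In that neighborhood the convex function
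\[
\Psi=|y-x-(1+x_3)z_*|-r(1+x_3)
\]
is at most $o(1)$ on $Z$. By Lemma \ref{l:cut}, $\Psi$ is not pseudoconvex at $p$.

We have $d\Psi(p)=(-\zeta,\theta)$. A vector $V\in\ker d\Psi(p)$ satisfies $\Psi''(V,V)=0$ exactly when $V_2=V_1+(V_1\cdot e_3)z_0$. So Lemma \ref{l:crit}(ii) forces
\[
\frac{\mu\theta}{\mu\theta\cdot\theta}=\frac{\e\zeta+(\e\zeta\cdot e_3)\nabla h(\theta)}{\e\zeta\cdot\zeta}.
\]
This says that the gradient of $(\e\zeta\cdot\zeta)/(\mu\theta\cdot\theta)$ vanishes at $\theta$. This quotient is locally Lipschitz and homogeneous of degree zero. By Alexandrov's theorem its gradient vanishes almost everywhere on $\{h>0\}$, so it is constant on each component of that set.

\emph{Step 4: $Q=\{0\}$.} If not, some component $\Theta$ of $\{h>0\}$ contains an open half-space. Let $\lambda>0$ be the value of the quotient on $\Theta$. Put $l(\theta)=\e\theta\cdot e_3/\e_{33}$ and $\theta'=(\theta_1,\theta_2)$. Completing the square as in \eqref{e:schur} gives, on $\Theta$,
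\[
(h+l)^2=q,\qquad q(\theta)=\frac{\lambda\,\mu\theta\cdot\theta-q_\e\theta'\cdot\theta'}{\e_{33}} .
\]
The quadratic form $q$ is nonnegative on a half-space, hence everywhere, and $q(e_3)>0$. If $q$ had rank one, its minimum over $\theta_3$ would vanish for every $\theta'$. Then $\lambda q_\mu=q_\e$, and the plane $\{x_3=0\}$ would be optic. So $q$ has rank at least two.

The zero set of $q$ is then at most a line, so $h+l$ has one sign on $\Theta$. The function $-\sqrt q$ is not convex on any open set. Therefore $h=h_*$ on $\Theta$, where $h_*=\sqrt q-l$.

The convex cone $\{h_*\le0\}$ is not a plane, since $q$ would vanish on that plane. So $\{h_*>0\}$ is connected. It contains $\Theta$ as an open and relatively closed subset, and hence equals $\Theta$. In particular
\[
h(-e_3)=\sqrt{q(e_3)}+1>1,
\]
which contradicts $Q\subset\{z_3\ge-1\}$.
\end{proof}

Once $Z$ is thin at one scale, birefringence lets us keep shrinking it until we reach the size of $X$. Put
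\[
\rho(s)=\max_{x_3\le s}|X(x)| .
\]

\begin{lemma}\label{l:tube}
There are $\delta,L,C_1>0$ such that the following holds for all small $s>0$ with $\rho=\rho(s)>0$. Let $D=\{|x|<\delta/2,\ x_3<s\}$. Then the set
\[
\{(x,y)\in D\times\hat B:\ |y-x|>C_1\rho\}
\]
is disjoint from $Z$, and the $L^1$ norm of $K$ on it is at most $\rho^{-L}$.
\end{lemma}

\begin{proof}
Since $\e(0)$ and $\mu(0)$ are not proportional, there is a basis $\theta^1,\theta^2,\theta^3$ such that $\e(0)\theta^j$ and $\mu(0)\theta^j$ are not parallel. Fix $a>0$ so small that this remains true for all covectors within distance $a$ of $\pm\theta^j$. Define the norm
\[
N(z)=\max_j|\theta^j\cdot z|+a|z| .
\]

Let $N(z_0)=1$. Choose $N_0(z)=\pm\theta^j\cdot z+a|z|$ with $N_0(z_0)=1$, and put $\Psi=N_0(y-x)-1$. At $p=(0,z_0)$ we have $d\Psi=(-\eta,\eta)$, where $\eta\cdot z_0=1$. The Hessian of $N_0$ is nonnegative with kernel $\R z_0$, so it is positive definite on $\ker\eta$. The vector
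\[
n_1+n_2=\frac{\mu(0)\eta}{\mu(0)\eta\cdot\eta}-\frac{\e(0)\eta}{\e(0)\eta\cdot\eta}
\]
is a nonzero element of $\ker\eta$. By Lemma \ref{l:crit}(ii), $\Psi$ satisfies the hypotheses of Lemma \ref{l:cut} for the constant coefficients $\e(0),\mu(0)$.

Take $\mathcal V\subset\{|x|<1,\ N(y-x)>1/2\}$, and cover $\{0\}\times\{N=1\}$ by finitely many of the resulting sets $\mathcal V'$. We obtain constants $c\in(0,1)$ and $C$ for which the following step is valid whenever $|x^*|$ and $t$ are small.

\begin{quote}
Suppose that over the ball $|x-x^*|<t$ we have $N(y-x)\le t$ on $Z$ and $N(X)\le t/2$. Then over $|x-x^*|<ct$ we have $N(y-x)\le(1-c)t$ on $Z$, and
\[
\|K\|_{L^1(|x-x^*|<ct,\ N(y-x)>(1-c)t)}\le C\big(1+\|K\|_{L^1(|x-x^*|<t,\ N(y-x)>t)}\big).
\]
\end{quote}

Put $t_j=(1-c)^jc\delta/4$, and let $D_j$ be the open $t_j/c$-neighborhood of $D$. The $t_j$-neighborhood of $D_{j+1}$ lies in $D_j$. By Lemma \ref{l:cone} and $dX(0)=0$, we can fix $\delta$, independently of $s$, so small that $N(y-x)<t_0$ on $Z$ over $|x|\le\delta$ and
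\[
N(X)\le C'\rho+t_j/4\quad\text{on }D_j .
\]
As long as $t_j\ge4C'\rho$, the step above carries the bound $N(y-x)\le t_j$ on $Z$ over $D_j$ to the index $j+1$.

Let $M_j$ be the supremum, over balls $O$ of radius $t_j$, of the $L^1$ norm of $K$ on $\{x\in O\cap D_j,\ N(y-x)>t_j\}$. Then $M_0$ is bounded independently of $s$. A covering by boundedly many balls of radius $ct_j$ gives $M_{j+1}\le C(1+M_j)$. After $O(\log(1/\rho))$ steps, $t_j$ is comparable to $\rho$ and $M_j$ is bounded by a fixed power of $1/\rho$. Covering $D$ by $O(\rho^{-3})$ balls completes the proof.
\end{proof}

\subsection*{Recovery of the displacement}
We test $\cT$ against functions that are separately harmonic to high order on the diagonal. Because $\e$ and $\mu$ are not proportional, these functions can have arbitrarily small support in $x$.

\begin{lemma}\label{l:formal}
Let $J\ge3$, and let $A(x)$ be a smooth symmetric matrix near $0$ with $\tr(\e A)=\tr(\mu A)=0$. For $\chi\in C_c^\infty$ supported near $0$ there is a function
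\[
w(x,y)=\sum_{j=2}^Jw_j(x,y-x),\qquad w_2(x,z)=-\tfrac12\chi(x)A(x)z\cdot z,
\]
such that $P_1w$ and $P_2w$ vanish to order $J-1$ on the diagonal. Each $w_j$ is a homogeneous polynomial of degree $j$ in $z$. Its coefficients are obtained from $\chi$ by fixed differential operators of order at most $j-2$.
\end{lemma}

The proof is in Appendix \ref{a:formal}.

\begin{proof}[Proof of Proposition \ref{p:loc}]
It suffices to show that $\rho(s)=0$ for some $s>0$. Suppose not, and let $s\to0$. Choose $x^*$ with $x^*_3\le s$ and $|X(x^*)|=\rho=\rho(s)$. Then $x^*\in\overline B$, so $x^*\to0$ and $\rho\to0$.

Apply Taylor's formula along segments of length $\sqrt\rho$ on which $x_3$ does not increase. Since $X$ is $C^{1,1}$, this gives $|dX|\le C\sqrt\rho$ on $\{x_3\le s\}$ near $0$. Put $\ell=\rho^{3/4}$. The ball of radius $\ell$ about $x^*-2\ell e_3$ lies in $D$, and on it
\begin{equation}\label{e:const}
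X=X(x^*)+O(\rho^{5/4}),\qquad dX=o(1).
\end{equation}
Let $\chi$ be a fixed bump function rescaled to this ball, with $\int\chi=\ell^3$. Let $w$ be given by Lemma \ref{l:formal}.

We first bound $\cT(w)$ using the potential. Let $\vartheta(y-x)$ be a smooth function with values in $[0,1]$ that vanishes for $|y-x|\le2C_1\rho$ and equals $1$ for $|y-x|\ge3C_1\rho$. On $D\times\hat B$ put
\[
f_1=P_2(W-\vartheta K),\qquad f_2=P_1(\vartheta K).
\]
Then $\cT=P_1f_1+P_2f_2$. By \eqref{e:K}, both $f_j$ are supported in $\{|y-x|\le3C_1\rho\}$. By Lemma \ref{l:tube}, each is a fixed second order operator applied to a function of $L^1$ norm $O(\rho^{-L})$. Inserting a cutoff at scale $\rho$, we get
\[
|\cT(w)|\le C\rho^{-L-2}\sum_{j=1}^2\|P_jw\|_{C^2(|y-x|\le4C_1\rho)}\le C_J\,\rho^{-L-2}\,\ell^{-J-2}\rho^{J-3}.
\]
Since $\rho/\ell=\rho^{1/4}$, a large fixed $J$ gives $\cT(w)=o(\ell^3\rho)$.

We now compute $\cT(w)$ from its definition. For $|y-x|\le\rho$,
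\[
\p_{x_i}\p_{y_j}w=\chi A_{ij}+O(\rho/\ell).
\]
Insert this and \eqref{e:const} into \eqref{e:T}, and compare with the preceding bound. With all matrices evaluated at $0$, the result is
\begin{equation}\label{e:final}
\sum_{i,j}A_{ij}\det\big(\mu e_j,X(x^*),\e e_i\big)=o(\rho).
\end{equation}

Choose an $\e$-orthonormal basis of covectors $\xi^1,\xi^2,\xi^3$ at $0$ with $\mu\xi^j=\lambda_j\e\xi^j$. For $i\ne j$, the matrix $A(0)=\xi^i\otimes\xi^j+\xi^j\otimes\xi^i$ satisfies both trace conditions. It has a smooth extension that satisfies them too, because $\e$ and $\mu$ are linearly independent near $0$. Then \eqref{e:final} becomes
\[
(\lambda_j-\lambda_i)\det\big(\e\xi^i,\e\xi^j,X(x^*)\big)=o(\rho).
\]
The medium is biaxial at $0$, so the $\lambda_j$ are distinct. Hence $X(x^*)=o(\rho)$, which contradicts $|X(x^*)|=\rho$.
\end{proof}

\section{Discussion}\label{s:disc}

Theorem \ref{t:main} gives uniqueness among all smooth media for an open and dense set of them. It does not cover every medium. Among those left out are media that are uniaxial on an open set, and biaxial media that contain a closed surface all of whose tangent planes are optic.

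Some restriction is unavoidable in an argument that uses only \eqref{e:link}. Let $\Omega$ be a ball, let $\e$ and $\mu$ be rotation invariant, and let $\psi$ be radial. For harmonic functions with angular parts $Y$ and $Y'$, the integral \eqref{e:T} contains the factor $\int_{S^2}dY\wedge dY'=0$. So the linking identity holds for every radial $\psi$, and such media require further terms of the expansion.

We have also used data on the whole boundary and at infinitely many frequencies. Our proof does not treat partial data or a single frequency.

\appendix

\section{Proof of (\ref{e:sym}): the boundary symbol}\label{a:bd}

Use the notation of Proposition \ref{p:bd}, with $s_1,s_2$ and $z$ regarded as functions of $x'$. Let $\chi(x')$ be a real cutoff supported near $x_0$. Let $u$ and $v$ be the $\e$-harmonic and $\mu$-harmonic functions with boundary values $\chi e^{i\lambda x'\cdot\xi'}$ and $\chi e^{-i\lambda x'\cdot\xi'}$. The usual boundary parametrix (see \cite{LeU}) gives, modulo $O(\lambda^{-\infty})$ in $C^\infty(\overline\Omega)$,
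\[
u\sim e^{i\lambda\xi\cdot x}\sum_{j\ge0}\lambda^{-j}u_j(x',\lambda x_3),\qquad
v\sim e^{i\lambda\eta\cdot x}\sum_{j\ge0}\lambda^{-j}v_j(x',\lambda x_3).
\]
Here $u_0=v_0=\chi$. All amplitudes are polynomial in the second variable and are supported over the support of $\chi$.

Let $b$ be the one-form $-\int_{x_3}^{\delta}\iota_{\p_3}(*_\mu dv)\,dx_3$, cut off to the chart. Since $*_\mu dv$ is closed, $db=*_\mu dv+O(\lambda^{-\infty})$. The form $b$ has an expansion of the same type, with leading term $\chi e^{i\lambda\eta\cdot x}b_0$ and $\eta\times b_0=\mu\eta$. The leading term of $\psi^*b$ is
\[
\chi\,e^{i\lambda(\eta\cdot x+x_3\,\eta\cdot z)}\big(b_0+(b_0\cdot z)e_3\big).
\]
The norm of $H_1$ grows at most polynomially in $\lambda$. So \eqref{e:link} and Stokes' theorem give
\[
\int_\Omega*_\e du\wedge(\psi^*b-b)=O(\lambda^{-\infty}).
\]

Put $\sigma=s_1+s_2$. Both $\sigma$ and $\sigma+\eta\cdot z$ have positive imaginary part. Integrate in $x_3$ and let $\lambda\to\infty$. Since $\chi$ is arbitrary, we find that
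\[
\frac{\e\xi\cdot b_0+(b_0\cdot z)(\e\xi\cdot e_3)}{\sigma+\eta\cdot z}=\frac{\e\xi\cdot b_0}{\sigma}.
\]
From $\xi+\eta=\sigma e_3$ and $\e\xi\cdot\xi=0$ we get $\sigma\,\e\xi\cdot e_3=\e\xi\cdot\eta$. Clearing denominators gives
\[
0=(b_0\cdot z)(\eta\cdot\e\xi)-(b_0\cdot\e\xi)(\eta\cdot z)=(\eta\times b_0)\cdot(\e\xi\times z)=\det(\mu\eta,\e\xi,z).
\]
This is \eqref{e:sym}. \qed

\section{Proof of Lemma \ref{l:formal}}\label{a:formal}

In the coordinates $x$ and $z=y-x$,
\[
P_1=(\p_x-\p_z)\cdot\e(x)(\p_x-\p_z),\qquad P_2=\p_z\cdot\mu(x+z)\p_z .
\]
The parts that lower the degree in $z$ by two are $L_1=\e(x)\p_z\cdot\p_z$ and $L_2=\mu(x)\p_z\cdot\p_z$. Let $\mathcal P_j$ be the space of homogeneous polynomials of degree $j$ in $z$. Consider
\[
\mathcal P_{j+1}\longrightarrow\mathcal P_{j-1}\oplus\mathcal P_{j-1}\longrightarrow\mathcal P_{j-3},
\]
with the maps $w\mapsto(L_1w,L_2w)$ and $(r_1,r_2)\mapsto L_1r_2-L_2r_1$.

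This sequence is exact in the middle. Indeed, its transpose is given by multiplication by the quadrics $\e\zeta\cdot\zeta$ and $\mu\zeta\cdot\zeta$. These are irreducible and not proportional, hence coprime. The ranks are constant for $x$ near $0$, so the first map has a right inverse on its range that depends smoothly on $x$.

The trace conditions give $L_1w_2=L_2w_2=0$. Suppose that $w_2,\dots,w_j$ have been found with
\[
P_i(w_2+\dots+w_j)=r_i+O(|z|^j),\qquad r_i\in\mathcal P_{j-1}.
\]
The terms of lowest degree in $P_1P_2=P_2P_1$ give $L_1r_2=L_2r_1$. So we can solve $L_iw_{j+1}=-r_i$ for $i=1,2$.

The $r_i$ involve at most one $x$-derivative of $w_j$, at most two of $w_{j-1}$, and none of the earlier terms. Hence $w_{j+1}$ involves at most $j-1$ derivatives of $\chi$. This completes the induction. \qed

\section{Proof of Lemma \ref{l:gen}}\label{a:gen}

Call a two-jet of a medium \emph{good} if it is biaxial and, for each optic plane field, brackets of length at most three span $\R^3$. The remaining jets form a closed semialgebraic set $\mathcal B$. We claim that it has codimension at least two.

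A repeated eigenvalue of a symmetric pencil is a condition of codimension two. On the biaxial set, each optic plane is locally a smooth function of $(\e,\mu)$. This function is a submersion, because it is equivariant under linear changes of variables. The induced map on two-jets is then also a submersion.

In suitable coordinates a plane field is spanned by $V_1=\p_1+a\p_3$ and $V_2=\p_2+b\p_3$. Then $[V_1,V_2]=f\p_3$ with $f=V_1b-V_2a$. Brackets of length at most three fail to span exactly when $f=V_1f=V_2f=0$. These are three independent conditions on the two-jet of $(a,b)$, which proves the claim.

Fix a Whitney stratification of $\mathcal B$. By Thom's theorem, the media whose two-jet is transverse to it at all points of $\overline\Omega$ form an open and dense set (see \cite{GM}). For such a medium, the points at which the jet is not good form a closed set contained in finitely many submanifolds of dimension at most one. Its complement $G$ in $\Omega$ is open, dense and connected.

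The jet is also good on an open piece of $\p\Omega$. That piece cannot be an integral surface of a bracket generating plane field. So it contains a point whose tangent plane is not optic, and (a) holds. \qed

\end{document}
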